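\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\muN}{\boldsymbol{\mu}_N}
\newcommand{\Mloc}{M^{\mathrm{loc}}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

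\title{\bf Resolving Wildly Ramified Local Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
A local model is a degeneration of a flag variety attached to a simplex in a
Bruhat--Tits building. Local models generalize the Mustafin variety of a simplex,
and they describe the singularities of Shimura varieties. Pappas conjectured that
each of them has an equivariant resolution with normal crossings special fiber,
without extension of the ground field. We prove this at every parahoric level
for products of Weil restrictions of tame groups along extensions whose
ramification index is not divisible by $p^2$. This includes wildly ramified
cases in which no log smooth model exists. The resolution is built over a
splitting field and then divided by a wild Galois group. As a consequence,
Shimura varieties of abelian type have regular normal crossings models at all
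odd primes of this kind.
\end{abstract}

\section{Introduction}

This paper constructs regular models of flag varieties over $p$-adic fields in
the presence of wild ramification. The degenerations to be resolved come from
configurations of lattices, and we begin with the most concrete case.

Let $K$ be a finite extension of $\mathbb{Q}_p$ with ring of integers $\cO_K$.
Let $F/K$ be a finite extension and $V$ an $F$-vector space of dimension $d$.
The Weil restriction $X=\Res_{F/K}\mathrm{Grass}(r,V)$ is a smooth projective
variety over $K$. An $\cO_F$-lattice $\Lambda\subset V$ is also an
$\cO_K$-lattice, so $X$ lies in the generic fiber of the Grassmannian of
$\cO_K$-summands of rank $r[F:K]$ in $\Lambda$.

\begin{defn}
For a finite set $\Gamma$ of lattices in $V$, let $\mathcal{M}_r(\Gamma)$ be the
closure of $X$ in the product of these Grassmannians over all $\Lambda\in\Gamma$.
\end{defn}

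For $F=K$ and $r=1$ this is the Mustafin variety of Cartwright, H\"abich,
Sturmfels and Werner \cite{CHSW}. It is regular with normal crossings special
fiber when $\Gamma$ is convex \cite{Mu,Fa1}. For $r>1$, or for ramified $F/K$,
this can fail even when $\Gamma$ is a simplex in the building. For a simplex,
$\mathcal{M}_r(\Gamma)$ is a local model of the group $\Res_{F/K}GL_d$ \cite{PR}.

In general, let $G$ be a reductive group over $K$, let $\cG$ be a parahoric group
scheme for $G$, and let $\mu$ be a conjugacy class of minuscule cocharacters.
Let $E/K$ be a finite extension over which $\mu$ is defined, for instance the
reflex field. The \emph{local model} $\Mloc$ is a normal, flat, projective
$\cO_E$-scheme with an action of $\cG$. Its generic fiber is the flag variety
$X$ of type $\mu$ \cite{PZ,Le,AGLR}. A conjecture of Pappas asserts that $\Mloc$
has an equivariant modification which is regular with simple normal crossings
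special fiber. See \cite{Pa}, and \cite[Conjecture 1.1]{YZZ2} for the statement
for arbitrary $G$.

\begin{defn}
The group $G$ is \emph{mildly ramified} if
$G^{\mathrm{ad}}\simeq\prod_j\Res_{F_j/K}H_j$, where each $H_j$ splits over a
tame extension of $F_j$ and no ramification index $e(F_j/K)$ is divisible by $p^2$.
\end{defn}

For $p\geq5$ every absolutely simple group splits over a tame extension, so only
the condition on $e(F_j/K)$ matters. It then holds for all groups of semisimple
rank less than $p^2$.

\begin{thm}\label{thm:main}
Let $G$ be mildly ramified, and let $\cG$, $\mu$ and $E$ be arbitrary. There is
a $\cG$-equivariant projective birational morphism $Y\to\Mloc$ over $\cO_E$,
which is an isomorphism on generic fibers, such that $Y$ is regular and its
reduced special fiber is a simple normal crossings divisor.
\end{thm}

In particular, $\mathcal{M}_r(\Gamma)$ has such a resolution for every simplex
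$\Gamma$ and all $r$, $d$ and $p$, provided that $p^2\nmid e(F/K)$.

\begin{cor}\label{cor:shimura}
Consider a Shimura variety of abelian type with parahoric level at $p>2$ and
sufficiently small level away from $p$. If its group is mildly ramified over
$\mathbb{Q}_p$, then its integral model from \cite{KPZ} has a projective
modification, with the same generic fiber, which is regular and whose reduced
special fiber has simple normal crossings.
\end{cor}

Resolutions of local models were found by Faltings \cite{Fa1} for $r=2$ and by
Genestier \cite{Ge} for $GSp_6$. Gora \cite{Go} approached the problem for $GL_d$
through Mustafin varieties. At maximal parahoric level and for odd $p$, Pappas
and Zachos \cite{PZa} treated quadrics, and Yang, Zachos and Zhao
\cite{YZZ1,YZZ2} treated symplectic and orthogonal Grassmannians. These results
concern tamely ramified groups. Wild Weil restrictions are usually handled by
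the splitting models of Pappas and Rapoport \cite{PR}, which require passing to
the Galois closure of $F$.

Theorem \ref{thm:main} includes the tame groups, but our concern is the wild
case. There the flag variety may have no log smooth model at all
(Remark \ref{rem:nolog}), so toroidal charts over $\cO_E$ are not available.
We do not prove the full conjecture. The cases $p^2\mid e(F_j/K)$, and the wildly
ramified absolutely simple groups for $p=2,3$, are not treated here.

The paper proceeds as follows. Section 2 describes local models by modifications
of torsors on a line, and groups the points of modification into clusters.
Section 3 constructs a sequence of weighted blow-ups by rescaling that line. It
borrows the idea of blowing up conical strata in increasing order from
MacPherson and Procesi \cite{MP}, and the presentation of weighted blow-ups by
torus actions from \cite{ATW,Wl}. In Section 4 we apply this construction at the
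origin and then at each cluster, over a Galois extension $L/E$. Section 5 is the
core of the paper. We show that wild inertia acts on the resulting model by
translations, and that after a suitable toric subdivision the quotient is
regular. Section 6 removes the remaining tame quotient singularities and
completes the proofs.

\section{Local Models and Clusters}

Let $H$ be a split reductive group, $S$ a scheme and $Q\in\cO(S)[v]$ a monic
polynomial. A \emph{modification along $Q$} is an $H$-torsor on $\PP^1_S$ with a
trivialization outside $Q=0$. By Beauville--Laszlo gluing, this notion depends
only on the formal neighborhood of $Q=0$, and it makes sense for smooth affine
groups defined only there. Modifications form the Beilinson--Drinfeld
Grassmannian, which is ind-projective for reductive $H$. On each bounded part
of it, the \emph{jet group} $H(\cO_S[v]/Q^k)$ acts for $k\gg0$ by changing the
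trivialization. We refer to \cite{Fa2,Zh} for these notions.

The local model depends only on the adjoint data \cite{AGLR}. We may therefore
assume that $G=\prod_j\Res_{F_j/K}H_j$, with $H_j$ tame and with
\emph{simply connected derived group}. Indeed, an adjoint $H_j$ can be replaced by
$(H_j^{\mathrm{sc}}\times T_j^{\mathrm{sc}})/Z_j$, where $T_j^{\mathrm{sc}}$ is
the abstract Cartan torus and $Z_j$ is the center of $H_j^{\mathrm{sc}}$. A
dominant coweight $\mu$ lifts to $(\mu,\mu)$, which has the same field of
definition. The kernel $T_j^{\mathrm{sc}}$ is an induced torus, so the new
parahoric is smooth and surjective over the adjoint one \cite[\S1.1]{KP}. An
action of the new parahoric on a flat model of $X$ thus factors through the
adjoint parahoric.

We use the following description of $\Mloc$. Let $\cO_j$ be the ring of integers
of the maximal unramified subextension of $F_j/K$, and let $P_j\in\cO_j[u]$ be
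the Eisenstein polynomial of a uniformizer of $F_j$. Pappas--Zhu and Levin extend
the parahoric of $H_j$ to a smooth affine group scheme $\cH_j$ over $\cO_j[u]$
with connected fibers. Then $\Mloc$ is the normalization of the closure of $X$
in the space of tuples of $\cH_j$-modifications along $P_j$. See \cite{PZ,Le} for
the construction and \cite[\S7]{AGLR}, \cite[\S3]{KPZ} for the comparison with
the canonical local model.

\begin{lem}\label{lem:unwind}
For suitable $N$, the pullback of $\cH_j|_{u\neq0}$ under $u=v^N$ extends to a
reductive group $\underline H_j$ over $\cO_j[v]$, equivariant for $\muN$, with
the following properties.
\begin{enumerate}
\item[(a)] After a finite unramified extension, $\underline H_j$ is a constant
split group $H$, and $\muN$ acts through a homomorphism
$\theta\colon\muN\to\mathrm{Aut}(H)$.
\item[(b)] Let $M$ be the closure of $X$, over $\cO_E$, in the space of tuples of
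$\underline H_j$-modifications along $P_j(v^N)$. Then $M$ is fixed pointwise by
$\muN$, and $\Mloc$ is its normalization.
\end{enumerate}
\end{lem}

\begin{proof}
After an unramified extension, $\cH_j|_{u\ne0}$ is by construction the twist of a
split group $H$ by a pinned action $\gamma$ of $\boldsymbol{\mu}_{e_0}$, where
$p\nmid e_0$. The parahoric belongs to a rational point $x$ of the standard
apartment, which we choose to be fixed by Frobenius. Take $N$ divisible by $e_0$
such that $\nu=Nx$ is a cocharacter of the adjoint torus. Over the $v$-line the
point $x$ is hyperspecial. Conjugation by $\nu(v)$, with the appropriate sign,
moves it to the origin. This gives (a), with
$\theta(\zeta)=\mathrm{Ad}\,\nu(\zeta)^{\pm1}\circ\gamma(\zeta^{N/e_0})$.

The Frobenius descent datum and the homomorphism $\cH_j\to H$ over the $v$-line
are defined for $v\neq0$. They extend over the generic point of $v=0$ by
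Bruhat--Tits theory in residue characteristic zero. They extend everywhere
because their sources are normal and their targets affine. We obtain
$\underline H_j$ and a proper map $\Mloc\to M$. It is an isomorphism on generic
fibers, where $v\mapsto u$ is a $\muN$-torsor near the zeros of $P_j$. It has
finite fibers, because a parahoric subgroup has finite index in the fixer of the
corresponding point of the extended building. Hence it is the normalization.
\end{proof}

We allow $p\mid N$. All that we need is that $\muN$ is linearly reductive.

Let $P$ be an Eisenstein polynomial of degree $e$ over a $p$-adic field. Two roots
$\alpha,\alpha'$ lie in the same \emph{cluster} if $|\alpha-\alpha'|<|\alpha|$.

\begin{lem}\label{lem:cluster}
Suppose that $p^2\nmid e$. Then each cluster has $1$ or $p$ elements, and its
elements are pairwise equidistant. A subgroup of wild inertia preserves each
cluster and acts on it trivially or transitively.
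\end{lem}

\begin{proof}
The polynomial $\alpha^{-e}P(\alpha u)$ reduces to $u^e-1$, which gives the sizes.
Wild inertia satisfies $|\sigma\alpha-\alpha|<|\alpha|$, and a nontrivial
$p$-subgroup of the symmetric group on $p$ letters is generated by a $p$-cycle.
If $p\mid e$, then the full wild inertia group acts nontrivially. For a $p$-cycle
$\sigma$ and $0<k<p$, each of $\sigma$ and $\sigma^k$ is a power of the other.
The ultrametric inequality gives $|\sigma^k\alpha-\alpha|=|\sigma\alpha-\alpha|$.
\end{proof}

\begin{example}\label{ex:hilbert}
Let $F/K$ be totally ramified of degree $p$, let $d=2$ and $r=1$, and let
$\Gamma$ be a single lattice. This is the case of Hilbert modular varieties.
The matrices $\left(\begin{smallmatrix}u-x&y\\ z&g(u)\end{smallmatrix}\right)$
with determinant $P(u)$ define a subscheme $yz=-P(x)$ of $\mathcal{M}_1(\Gamma)$.
Its special fiber is $yz=-x^p$. If we rescale $(x,y,z)$ by
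$(\alpha,\alpha^{p-1},\alpha)$, for a root $\alpha$, then the special fiber
becomes $yz=-(x-1)^p$. The singularity has only moved. To remove it we must
rescale the original difference $x-\alpha$, which is not defined over $K$.
Note, however, that the $K$-rational function $x$ approximates $\alpha$ to
exactly the precision of this second rescaling. Lemma \ref{lem:center} produces
such a function in general. \qed
\end{example}

\section{Rescaling}\label{sec:rescale}

In this section $R$ is the ring of integers of a $p$-adic field, $H$ is split
reductive over $R$, and $\theta$ is an action of $\muN$ on $H$. Fix finitely many
elements $b_k\in R$ and put
\[ Q_s(v)=\prod_k\,(v^N-s^Nb_k). \]
Let $\Gr\to\A^1_R$ be the space of modifications along $Q_s$, where $s$ is the
coordinate on $\A^1_R$. The group $\Gm$ acts by $(t\cdot z)(v)=z(v/t)$, and this
multiplies $s$ by $t$. The group $\muN$ acts through $v$ and $\theta$, and it
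fixes $s$. Let $\cK_H$ be the jet group, and let $\cK$ be the neutral component of
its $\muN$-fixed subgroup. Both are smooth over $\A^1_R$, and products with them
are taken over $\A^1_R$. We fix a closed subscheme $\bM\subset\Gr^{\muN}$ which is
projective over $\A^1_R$ and stable under $\Gm$ and $\cK$.

The \emph{level} of a dominant coweight $\lambda$ is
$\ell(\lambda)=\langle2\rho,\lambda\rangle$. It is strictly increasing for the
dominance order. The Cartan and Birkhoff decompositions give the following facts
about geometric points \cite[\S2]{Zh}.
\begin{itemize}
\item The fiber $s=0$ is the affine Grassmannian. A point $z$ of it lies in the
Schubert cell $\Gr_\lambda$ if and only if $\lim_{t\to\infty}t\cdot z\in Hv^\lambda$.
We call $\ell(\lambda)$ the \emph{Schubert level} of $z$. The coweight $\lambda$
can only decrease under specialization.
\item For any $s$, the torsor underlying $z$ has a splitting type $\beta$ on
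$\PP^1$, and $\lim_{t\to0}t\cdot z\in Hv^\beta$. We call $\ell(\beta)$ the
\emph{splitting level} of $z$. The coweight $\beta$ can only increase under
specialization.
\item If $z\in\Gr_\lambda$, then $\beta\leq\lambda$, with equality only for
$z\in Hv^\lambda$.
\end{itemize}
Let $U_i\subset\bM$ be the complement of the points with $s=0$ and Schubert level
at most $i$, so that $U_{-1}=\bM$. Let $V_i\subset\bM$ be the set of points of
splitting level at most $i$. Both sets are open, and $U_i$ is $\cK$-stable. Let
$C_i$ be the part of the fixed scheme $\bM^{\Gm}$ of level $i$, and let $W_i$ be
its attractor for $t\to0$.

\begin{lem}\label{lem:slice}
The scheme $W_i$ is closed in $V_i$, and it is an affine cone over $C_i$. We have
$W_i\subset U_{i-1}$ and $W_i\cap U_i=W_i\setminus C_i$. The scheme $C_i$ lies in
$\bigsqcup_{\ell(\lambda)=i}Hv^\lambda$. The action map $\cK\times W_i\to\bM$ is
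smooth, and its image contains all points with $s=0$ and Schubert level $i$.
\end{lem}

\begin{proof}
Let $\bN\subset\Gr$ be the schematic image of $\cK_H\times\bM$. It is stable under
$\cK_H$, $\Gm$ and $\muN$, and it embeds $\Gm$-equivariantly in a projective space
over $\A^1_R$. Hence the attractor of each fixed component is locally closed and
is a cone over that component. Let $W\subset\bN$ be the union of the attractors
of level $i$, so that $W_i=W\cap\bM$. The first two sentences of the lemma follow
from the facts listed above.

We compute the formal completion of $\bN$ at the point $v^\lambda$ of the fiber
$s=0$. When $s$ is nilpotent, $\Gr$ is the usual affine Grassmannian. Its big
cell at $v^\lambda$ is a product $\mathcal U^+\times\mathcal U^-$. Here
$\mathcal U^+$ is a smooth group of positive loops, on which $\Gm$ has weights
$\leq0$, and $\mathcal U^-$ consists of negative loops, with weights $>0$. Since
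$\bN$ is stable under $\mathcal U^+$, it is formally a product
$\mathcal U^+\times\bN'$, where $\bN'\subset\mathcal U^-\times\A^1$. The fixed
scheme is $(\mathcal U^+)^{\Gm}$, which is open in $Hv^\lambda$, and $W$ is
$(\mathcal U^+)^{\Gm}\times\bN'$. Thus $\cK_H\times W\to\bN$ is smooth at
$(1,v^\lambda)$, and by conjugation at $(1,hv^\lambda)$ for all $h\in H$. Its
smooth locus is open and stable under $\cK_H$ and $\Gm$, so the map is smooth
everywhere.

Taking $\muN$-fixed points preserves smoothness of morphisms. Restricting to
$\cK$ and to the $\cK$-stable subscheme $\bM$, we find that
$\cK\times W_i\to\bM$ is smooth. Its image is open and $\Gm$-stable and contains
$C_i$. So it contains every point that tends to $C_i$ as $t\to\infty$.
\end{proof}

Take the schematic closure of $\{(t\cdot z',t,z'):t\in\Gm,\ z'\in U_i\}$ in
$U_{i-1}\times\A^1\times U_i$. Let $B_i$ be the open part consisting of those
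$(z,t,z')$ for which either $t\neq0$, or $z\in\cK W_i$ and $z'\in V_i$. The group
$\Gm$ acts on $B_i$ by $c(z,t,z')=(z,ct,c^{-1}\cdot z')$. The group $\cK$ acts by
\[ g(z,t,z')=(gz,\,t,\,g^tz'),\qquad\text{where } g^t(v)=g(tv). \]
This preserves $B_i$, because $g^0$ is constant and so preserves splitting types.

\begin{lem}\label{lem:step}
\begin{enumerate}
\item[(a)] The map $[B_i/\Gm]\to U_{i-1}$ is proper, and it is an isomorphism over
$U_i$. The divisor $t=0$ is relatively anti-ample.
\item[(b)] The map $(z',t)\colon[B_i/\cK]\to[U_i/\cK]\times\A^1$ is smooth.
\item[(c)] On the subscheme $t=0$, the map $z$ factors through the Schubert cells
of level $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $W^\circ=W_i\setminus C_i$. We claim that the pullback of $B_i$ under the
smooth map $\cK\times W_i\to U_{i-1}$ is $\cK\times(\A^1\times W^\circ)$, with
\begin{equation}\label{eq:chart}
 (g,t,w)\;\longmapsto\;(z,t,z')=\bigl(g(t\cdot w),\;t,\;g^tw\bigr).
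\end{equation}
Schematic closure commutes with this pullback. Write $z=gw_0$ with $w_0\in W_i$,
and replace the coordinate $z'$ by $w=(g^t)^{-1}z'\in U_i$. The open condition
becomes ``$t\neq0$ or $w\in V_i$''. In this open set, the conditions $w\in W_i$
and $w_0=t\cdot w$ define a closed subscheme. For $t\ne0$ this is clear, and for
$w\in V_i$ it holds because $W_i$ is closed in $V_i$. This subscheme is
$\cK\times(\A^1\times W^\circ)$. It is the given graph for $t\neq0$, and $t$ is a
non-zero-divisor on it. So it is the closure, as claimed.

For $t=0$ we have $t\cdot w\in C_i$, which gives (c). It follows that $t$ is
invertible over $U_i$, and there $B_i=\Gm\times U_i$. The stack
$[(\A^1\times W^\circ)/\Gm]$ is the weighted blow-up of the cone $W_i$ along its
vertex, which gives (a). In the chart (\ref{eq:chart}), the map in (b) is
isomorphic to $(g,t,w)\mapsto(w,t)$. This is smooth, since $W_i\to[\bM/\cK]$ is
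smooth by Lemma \ref{lem:slice}.
\end{proof}

We now iterate. The result has a modular description on flat schemes.

\begin{defn}\label{def:seq}
Let $S$ be a flat $R$-scheme and $0\neq\delta\in R$. Let $z$ be a modification
over $S$ along a polynomial $Q$ such that $\delta^{-\deg Q}Q(\delta v)$ has
coefficients in $\cO(S)$. Functions $t_0,\ldots,t_{n-1}$ on $S$ form a
\emph{rescaling sequence} for $(z,\delta)$ if the following conditions hold for
all $i$, with $\tau_i=t_0\cdots t_i$ and $z_{-1}=z$.
\begin{enumerate}
\item[(R1)] $\tau_i$ divides $\delta$, and $z_i=\tau_i^{-1}\cdot z$ extends from
$S[1/p]$ to $S$.
\item[(R2)] At points where $\delta/\tau_i$ vanishes, $z_i$ has Schubert level $>i$.
\item[(R3)] At points where $t_i$ vanishes, $z_{i-1}$ has Schubert level $i$ and
$z_i$ has splitting level $\leq i$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:flow}
Suppose that $U_{n-1}$ is flat over $\A^1_R$. Let $M_\delta$ be the closure of the
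generic fiber of $\bM|_{s=\delta}$. On flat $R$-schemes, the pairs consisting of a
point $z$ of $M_\delta$ and a rescaling sequence of length $n$ are represented by
a flat $R$-scheme $Z$. It has these properties.
\begin{enumerate}
\item[(a)] The map $[Z/\Gm^n]\to M_\delta$ is proper, it is an isomorphism on
generic fibers, and it has a relatively ample divisor supported in the special
fiber.
\item[(b)] The following map, given by $z_{n-1}$ and the $t_i$, is smooth:
\[ [Z/\cK]\longrightarrow[U_{n-1}/\cK]\times_{\A^1}
\Spec R[t_0,\ldots,t_{n-1},s]/(t_0\cdots t_{n-1}s-\delta). \]
\item[(c)] On the subscheme $t_i=0$, the map $z_{i-1}$ factors through the
Schubert cells of level $i$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B=B_0\times_{U_0}B_1\times_{U_1}\cdots\times_{U_{n-2}}B_{n-1}$. By Lemma
\ref{lem:step}(b), base change and induction, the map
$[B/\cK]\to[U_{n-1}/\cK]\times\A^n$ is smooth. Let $Z\subset B$ be defined by
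$s(z)=\delta$. Since $s(z)=t_0\cdots t_{n-1}s(z_{n-1})$, we get (b). The target in
(b) is flat over $R$. Hence $Z$ is flat and maps to $M_\delta$. Parts (a) and (c)
follow from Lemma \ref{lem:step}. Finally, if $S$ is flat then $S[1/p]$ is
schematically dense in $S$. So (R1)--(R3) say precisely that
$(z_{i-1},t_i,z_i)\in B_i(S)$ for all $i$.
\end{proof}

\begin{lem}\label{lem:invariance}
Rescaling sequences are preserved by the following operations:
\begin{enumerate}
\item[(a)] multiplying $v$, $\delta$ or the $t_i$ by units;
\item[(b)] applying to $z$ an automorphism of $H$ defined on the formal
neighborhood of $Q=0$;
\item[(c)] translating $v$ by a multiple of $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is clear. An automorphism $\gamma(v)$ changes $z_i$ by $\gamma(\tau_iv)$.
This preserves Schubert levels, and it is constant where $t_i$ vanishes. A
translation by $c\delta$ translates $z_i$ by $c\delta/\tau_i$. This preserves
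splitting types, and it is trivial wherever a Schubert level is tested.
\end{proof}

\section{A Model over the Splitting Field}\label{sec:upstairs}

We return to the scheme $M$ of Lemma \ref{lem:unwind}. Let $L/K$ be a finite
Galois extension that contains $E$, the $N$th roots of all roots of the $P_j$, and
a sufficiently large unramified extension. Put $R=\cO_L$ and $\Sigma=\Gal(L/E)$,
and let $\varpi$ be a uniformizer of $R$. Then $M_R=\prod_aM_a$, where $a$ runs
over the $\cO_K$-embeddings $\cO_j\to R$ for all $j$. Each $a$ comes with a split
group $H_a$, an action $\theta_a$ and a polynomial $P_a$, all defined over an
unramified extension of $K$.

\medskip\noindent\emph{Rescaling at the origin.}
Choose $\delta_a\in R$ such that $\delta_a^N$ is a root of $P_a$. Apply Section
\ref{sec:rescale} with the units $b_\alpha=\alpha/\delta_a^N$, where $\alpha$ runs
over the roots. Then $M_a$ lies in the fiber $s=\delta_a$. Let $\bM_a$ be the
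closure of the $\Gm$-orbit of its generic fiber. For $n\gg0$ we have
$U_{n-1}=\{s\neq0\}=\Gm\times M_a'$, where $M_a'$ is the fiber at $s=1$. This
fiber is flat over $R$, so Proposition \ref{prop:flow} applies. We use the same
$n$ for all $a$. We get a scheme $Z_a$ with functions $t_{a,i}$, whose product
$\tau_a$ is a unit multiple of $\delta_a$, and with a map $Z_a\to M_a'$.

\medskip\noindent\emph{Rescaling at the clusters.}
The modifications in $M_a'$ are supported where $v$ is invertible, and there
$\muN$ acts freely. They descend to modifications for a reductive group
$H_a^\flat$, a form of $H_a$, on the line with coordinate $u/\delta_a^N$. Distinct
clusters give disjoint divisors on this line. Hence
\[ [M_a'/\cK]=\prod_C\,[M_C/\cK_C], \]
where $C$ runs over the clusters of $P_a$ and $\cK_C$ is the jet group along $C$.
We identify $H_a^\flat$ with $H_a$ on the formal neighborhood of $C$. Then $M_C$
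is the closure of a product of minuscule Schubert cells $\Gr_{\mu_\alpha}$, one for
each $\alpha\in C$. If $|C|=1$, then $M_C$ is smooth.

Suppose that $|C|=p$. Choose distinct $\alpha_C,\alpha'\in C$ and put
$\delta_C=(\alpha'-\alpha_C)/\delta_a^N$. In the coordinate
$(u-\alpha_C)/\delta_a^N$, the points of $C$ have the form $\delta_Cb_\alpha$. By
Lemma \ref{lem:cluster}, these new $b_\alpha\in R$ have distinct reductions. Apply
Section \ref{sec:rescale} again, now with $N=1$, to the closure $\bM_C$ of the
$\Gm$-orbit of the generic fiber of $M_C$.

The scheme $\bM_C$ is the image of the convolution of the $\Gr_{\mu_\alpha}$,
which is smooth and projective over $\A^1_R$. The convolution map is an
isomorphism over $s\ne0$ and over the open cell $\Gr_{\sum\mu_\alpha}$ of the
fiber $s=0$. All other cells in that fiber have $\lambda<\sum\mu_\alpha$. So for
$n=\ell(\sum\mu_\alpha)$ the scheme $U_{n-1}$ is smooth over $\A^1_R$. Proposition
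\ref{prop:flow} gives $Z_C\to M_C$, with functions $t_{C,i}$ for
$i<\ell(\sum\mu_\alpha)$. From now on $C$ always denotes a cluster of size $p$.

Let $Z$ be obtained from $\prod_aZ_a$ by pulling back all the maps $Z_C\to M_C$.
Two applications of Proposition \ref{prop:flow}(b) show that $Z$ is smooth over
\[ \bA=\Spec R[t_{a,i},\,s_a^{\pm1},\,t_{C,i},\,s_C]\Big/
\Bigl(s_a\prod_it_{a,i}-\delta_a,\;\;s_C\prod_it_{C,i}-\delta_C\Bigr). \]
Let $\mathcal Z$ be the stack quotient of $Z$ by the torus that rescales the
$t_{a,i}$ and $t_{C,i}$. It is proper over $M_R$, with generic fiber $X_L$.

By Lemma \ref{lem:invariance}, the functor represented by $Z$ does not depend on
$\delta_a$, $\alpha_C$, $\alpha'$ or the trivializations of the groups.
Therefore $\Sigma$ acts on $Z$, permuting the indices $a$ and $C$. By the same
lemma, the jet groups of the $\cH_j$ act on $Z$ and fix all the functions $t$.
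This action factors through $\cG$, because it does so on the generic fiber and
the kernel of the map to $\cG$ is flat.

\medskip\noindent\emph{Toric subdivision.}
The \emph{radius} of a cluster $C$ of $P_a$ is the function
\[ \rho_C=\tau_a^N\prod_it_{C,i}. \]
It is the total factor by which $u-\alpha_C$ has been rescaled. Fix a finite set
$\Phi$ of Laurent monomials in $\varpi$ and the $\rho_C$. We will specify it in
the proof of Theorem \ref{thm:descent}.

\begin{prop}\label{prop:upstairs}
There is a flat scheme $\tilde Y$ over $M_R$, with compatible actions of $\Sigma$
and $\cG$ and a commuting action of a split torus $T=\Gm^m$, and with
$\Sigma$-invariant functions $q_1,\ldots,q_m$, such that:
\begin{enumerate}
\item[(a)] $\tilde Y$ is regular, its generic fiber is $X_L\times T$, and its
special fiber has support $q_1\cdots q_m=0$. The $q_r$ that vanish at a point are
part of a regular system of parameters.
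\item[(b)] $\tilde Y$ is affine over a quotient $\tilde Y/\!/T$, which is
projective over $M_R$.
\item[(c)] $\tilde Y$ is covered by open sets $Z\times_\bA\bA_\kappa$. Here
$\bA_\kappa$ is open in
$\Spec R[q_1,\ldots,q_m,x_0^{\pm1}]/(\varpi-x_0q^h)$ for a monomial $q^h$, and the
$t_{a,i}$ and $t_{C,i}$ are monomials in the $q_r$. On each of these sets, $\Phi$
is totally ordered by divisibility.
\end{enumerate}
\end{prop}

\begin{proof}
The scheme $\bA$ is toric over $R$. It is normal, since its generic fiber is
smooth and its special fiber is reduced. Its cone consists of the nonnegative
vectors $(d_0,d_{a,i},d_{C,i})$ with
\[ \sum_id_{a,i}=\ord(\delta_a)\,d_0,\qquad\sum_id_{C,i}\leq\ord(\delta_C)\,d_0, \]
where $d_0$ is the order of $\varpi$. The group $\Sigma$ permutes the coordinates,
and the elements of $\Phi$ give linear forms. Cut the cone by all hyperplanes on
which two of these forms agree, and by their $\Sigma$-translates. Refine the result
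to a $\Sigma$-invariant projective unimodular fan \cite{AW}. After a barycentric
subdivision, no cone contains two rays from one $\Sigma$-orbit.

This fan defines a projective toroidal modification $\mathcal Y\to\mathcal Z$.
Each orbit of rays gives a divisor $D_r$ on $\mathcal Y$ that is invariant under
$\Sigma$ and $\cG$. Let $\tilde Y\to\mathcal Y$ be the $T$-torsor of generators
$q_r$ of the ideals of the $D_r$. Over the chart of a cone $\kappa$, the $q_r$
whose orbit has no ray in $\kappa$ are units. The coordinates of the rays of
$\kappa$ express $\varpi$ and the $t$'s, up to units, as monomials in the other
$q_r$. Taking these monomials as the $t$'s identifies this part of $\tilde Y$ with
$Z\times_\bA\bA_\kappa$. This proves (c). It also proves (a), because $Z\to\bA$ is
smooth and $\bA_\kappa$ is regular with the $q_r$ as parameters.

The stack $\mathcal Y=[\tilde Y/T]$ is proper over $M_R$ and has finite
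diagonalizable stabilizers. Every step of its construction has a relatively ample
divisor. So its coarse space is projective over $M_R$, and $\tilde Y$ is affine
over this coarse space.
\end{proof}

\section{Wild Descent}\label{sec:descent}

The quotient of a regular scheme by a wild group action is usually singular. The
aim of this section is to show that in our situation it is not.

\begin{thm}\label{thm:descent}
For a suitable set $\Phi$, the quotient $\tilde Y/\Sigma$ is regular, and the
$q_r$ define a simple normal crossings divisor on it.
\end{thm}

The generic fiber of the quotient is $X\times T$, so it suffices to consider an
$\overline{\mathbb{F}}_p$-point $y$ of $\tilde Y$. Let $(A,\fm)$ be the completed
strict local ring at $y$, and let $I\subset\Sigma$ be the stabilizer of $y$. Then
$I$ acts faithfully on $A$ and trivially on $A/\fm$. The ring $A^I$ is the
completed strict local ring of the quotient, and $A$ is finite over it. We fix a
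chart as in Proposition \ref{prop:upstairs}(c). The functions $t_{a,i}$,
$t_{C,i}$ and $\rho_C$ are monomials in the $q_r$, so they lie in $A^I$.

\begin{lem}\label{lem:wild}
The group $I$ lies in the wild inertia group. In particular, it fixes each index
$a$ and preserves each cluster.
\end{lem}

\begin{proof}
An element $\sigma\in I$ acts trivially on the residue field of $L$. Since $x_0$
is a unit, we have $\sigma(\varpi)/\varpi=\sigma(x_0)/x_0\equiv1$ modulo $\fm$.
\end{proof}

The point $z\in M(A)$ is $I$-invariant. So are its rescalings $z_{a,i}$ at the
origin, because over $A[1/p]$ they arise from $z$ by substitutions with invariant
coefficients. Near a cluster $C$, we use the invariant coordinate $u/\tau_a^N$ in
place of $u/\delta_a^N$. We also trivialize $H_a^\flat$ on the formal neighborhood
of $C$ over the strictly henselian ring $A^I$. Both changes are allowed by Lemma
\ref{lem:invariance}. With these choices the modification at $C$ is invariant. Its
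rescalings $z_{C,i}$ need not be, because they are centered at $\alpha_C$. The
next lemma supplies an invariant center.

\begin{lem}\label{lem:center}
For each cluster $C$ there exists $c_C\in A^I$ such that
$x_C=(\alpha_C-c_C)/\rho_C$ lies in $A$.
\end{lem}

\begin{proof}
If $I$ fixes $\alpha_C$, take $c_C=\alpha_C$. Otherwise $I$ is transitive on $C$,
by Lemma \ref{lem:cluster}. Since the modification at $C$ is invariant, all the
$\mu_\alpha$ are then equal to one minuscule coweight $\mu$.

Put $\rho_i=\tau_a^Nt_{C,0}\cdots t_{C,i}$. We show by induction on $i$ that
$\alpha_C\in A^I+\rho_iA$. For $i=-1$ this holds because $\tau_a^N$ divides
$\alpha_C$. Suppose that $\alpha_C=c+\rho_{i-1}x$ with $c\in A^I$ and $x\in A$.
The rings $A^I$ and $A$ have the same residue field, so we may assume that
$x\in\fm$. Put $t=t_{C,i}$. It suffices to show that $x$ is congruent modulo $t$
to an element of $A^I$, and we may assume that $t\in\fm$.

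Consider the two coordinates
\[ w=\frac{u-\alpha_C}{\rho_{i-1}}\qquad\text{and}\qquad
   w'=\frac{u-c}{\rho_{i-1}}=w+x. \]
Written in the coordinate $w'$, the modification $z_{C,i-1}$ is $I$-invariant, so
it is defined over $A^I$. Its polynomial $Q\in A^I[w']$ satisfies $Q\equiv w^p$
modulo $t$. Hence the modification is represented by a loop
\[ g\in H_a\bigl(A^I[\![w']\!][1/Q]\bigr). \]
By Proposition \ref{prop:flow}(c), its reduction modulo $t$ lies in a Schubert
cell of level $i<\ell(p\mu)$. As $A/t$ is strictly henselian, this means that
\begin{equation}\label{eq:cartan}
 g\equiv h_1w^\lambda h_2\pmod t,\qquad h_1,h_2\in H_a\bigl((A/t)[\![w]\!]\bigr),
\end{equation}
for a dominant coweight $\lambda<p\mu$.

We claim that $\lambda$ is not divisible by $p$ in the cocharacter lattice.
Suppose that $\lambda=p\lambda'$. Then $p(\mu-\lambda')$ is a nonzero sum of
positive coroots. The derived group is simply connected, so the quotient of the
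cocharacter lattice by the coroot lattice is torsion free. Hence
$\lambda'<\mu$ with $\lambda'$ dominant. This is impossible for minuscule $\mu$.

The dominant weights generate the character lattice, so there is a dominant
weight $\chi$ with $p\nmid\langle\chi,\lambda\rangle$. Let $g$ act on the Weyl
module of lowest weight $-\chi$. For large $k$, the matrix $Q^kg$ has entries in
$A^I[\![w']\!]$, and the integer $n=kp-\langle\chi,\lambda\rangle$ is positive
and prime to $p$. By (\ref{eq:cartan}), all entries of $Q^kg$ are divisible by
$w^n$ modulo $t$, and some entry $f$ is $w^n$ times a unit modulo $t$. Let
\[ (w')^n+\beta\,(w')^{n-1}+\cdots\;\in A^I[w'] \]
be the Weierstrass polynomial of $f$. By uniqueness of Weierstrass preparation
over $A/t$, it reduces to $w^n=(w'-x)^n$. Thus $x\equiv-\beta/n$ modulo $t$, and
$-\beta/n\in A^I$.
\end{proof}

The last step is the classical Tschirnhaus transformation. It is not available
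for $Q$, whose degree is $p$. The loop $g$ provides another polynomial to which it
does apply.

\begin{lem}\label{lem:generate}
The $A^I$-algebra $A$ is generated by $x_0$ and the $x_C$.
\end{lem}

\begin{proof}
Let $A_0$ be the subalgebra that they generate. It is local, with the same residue
field as $A$. It contains $\varpi=x_0q^h$, and hence $R$. The modifications $z$ and
$z_{a,i}$ are defined over $A^I$. The modification $z_{C,i}$ becomes invariant in
the coordinate $(u-c_C)/\rho_i$. This coordinate differs from
$(u-\alpha_C)/\rho_i$ by $x_C\rho_C/\rho_i\in A_0$. So $z_{C,i}$ is defined over
$A_0$.

Thus (R1) holds over $A_0$ for all our rescaling sequences. The pointwise
conditions (R2) and (R3) hold because $\Spec A\to\Spec A_0$ is surjective.
Therefore $\Spec A\to Z\times_\bA\bA_\kappa$ factors through $\Spec A_0$. It
follows that the maximal ideal of $A_0$ generates $\fm$. Nakayama's Lemma gives
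$A_0=A$.
\end{proof}

The group $I$ acts on these generators by translations:
\begin{equation}\label{eq:translate}
 \sigma x_0-x_0=\frac{\sigma\varpi-\varpi}{q^h},\qquad
 \sigma x_C-x_C=\frac{\sigma\alpha_C-\alpha_C}{\rho_C}.
\end{equation}
Each numerator is a constant in $R$, and each denominator is a monomial. We
combine this with the following criterion. For groups of prime order it should be
compared with the theorem of Kir\'aly and L\"utkebohmert \cite{KL}. Our group $I$
can be much larger, since many clusters may occur.

\begin{lem}\label{lem:free}
Let $I$ be a group of $n$ automorphisms of a local domain $A$, and suppose that
$A=A^I[x_1,\ldots,x_k]$. Consider the matrix with entries
\[ \prod_j(\sigma x_j-x_j)^{e_j}, \]
with rows indexed by $\sigma\in I$ and columns by $e\in\{0,\ldots,n-1\}^k$. If its
$n\times n$-minors generate a principal ideal, then $A$ is a free $A^I$-module.
\end{lem}

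\begin{proof}
For $f\in A$, let $\hat f\colon I\to A$ be the function $\sigma\mapsto\sigma f$.
Let $\mathcal R$ be the $A$-span of all $\hat f$. This is the $A$-algebra generated
by the functions $\hat x_j-x_j$. Each of them satisfies a monic equation of degree
$n$ over $A$. So $\mathcal R$ is spanned by the columns of our matrix. It has rank
$n$, by linear independence of field automorphisms. Since $A$ is local, one of the
minors generates the ideal of minors. By Cramer's rule, the corresponding columns
are a basis of $\mathcal R$. By Nakayama's Lemma, $\mathcal R$ also has a basis of
the form $\hat f_1,\ldots,\hat f_n$.

For $f\in A$ there are thus unique $a_l\in A$ with $\sigma f=\sum_la_l\,\sigma f_l$
for all $\sigma\in I$. Applying an element of $I$ permutes these equations, so
uniqueness gives $a_l\in A^I$. Hence $f_1,\ldots,f_n$ is a basis of $A$ over $A^I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
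Form the matrix of Lemma \ref{lem:free} for the generators $x_0$ and $x_C$. By
(\ref{eq:translate}), each column is a vector with entries in $R$, divided by a
monomial in $q^h$ and the $\rho_C$. Since $q^h$ is a unit multiple of $\varpi$,
each nonzero minor is a unit times
\[ \varpi^b\prod_C\rho_C^{-e_C}. \]
The exponents that occur depend only on the subgroup $I$ and on the constants
$\varpi$ and $\alpha_C$. They do not depend on the subdivision or on the point $y$.
Let $\Phi$ be the finite set of monomials that arise in this way, for all subgroups
$I\subset\Sigma$.

By Proposition \ref{prop:upstairs}(c), the minors are then totally ordered by
divisibility. Lemmas \ref{lem:generate} and \ref{lem:free} show that $A$ is free
over $A^I$. Let $J\subset A^I$ be generated by any subset of the $q_r$ that vanish
at $y$. Then $A/JA$ is regular, and it is finite and faithfully flat over $A^I/J$.
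Hence $A^I/J$ is regular of the same dimension. This proves both assertions.
\end{proof}

\section{Regular Models}

It remains to divide by $T$. Its stabilizers are diagonalizable, and we can use
two known results. A \emph{toroidal scheme} is a log regular scheme with a Zariski
log structure.

The first result is torification \cite[Theorems 1.1.2 and 1.1.3]{AT}. Let a
diagonalizable group act on a toroidal scheme that is affine over its quotient.
Assume that the stabilizers act trivially on the characteristic monoids, and that
the action is free over a dense open subset of the quotient. Then there is an
equivariant blow-up whose quotient is toroidal and is a blow-up of the original
quotient. The new boundary comes from the old boundary and the exceptional divisor.
The blow-up is trivial over any open set of the quotient where the action is free
and the boundary is empty. It is functorial for surjective strict equivariant
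morphisms that are pulled back from the quotients.

The second result is that a toroidal scheme has a projective desingularization by
log blow-ups, which is functorial for strict smooth morphisms
\cite[Expos\'e VIII, \S3.4]{ILO}. It does not change the complement of the
boundary, and the new boundary has simple normal crossings.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y_1=\tilde Y/\Sigma$. By Theorem \ref{thm:descent} it is toroidal, with the
special fiber as boundary. It is affine over $Y_1/\!/T=(\tilde Y/\!/T)/\Sigma$,
which is projective over $M$. The torus $T$ preserves each boundary component, and
it acts freely on the generic fiber $X\times T$. Torification yields a toroidal
scheme $Y_2$ that is projective over $M$, with generic fiber $X$ and with the
special fiber as boundary. Let $Y$ be its desingularization.

The group $\cG$ acts on $Y_1$ and commutes with $T$. The action map and the
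projection $\cG\times Y_1\to Y_1$ are smooth, surjective and pulled back from the
quotients by $T$. By functoriality, the action lifts to $Y_2$ and then to $Y$.
Finally, $Y$ is normal, so $Y\to M$ factors through the normalization $\Mloc$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shimura}]
By \cite[\S1.1]{KPZ}, the integral model $\mathcal S$ has a smooth morphism to
$[\Mloc/\cG']$, where $\cG'$ is the parahoric of the adjoint group. This group acts
on $Y$, as noted in Section 2. Let $\mathcal S'$ be the pullback of $[Y/\cG']$ to
$\mathcal S$. Every step in the construction of $Y$ has a relatively ample divisor
supported in the special fiber. Such a divisor on $Y$ is invariant, since $\cG'$ is
smooth with connected fibers. So $\mathcal S'$ is a scheme that is projective over
$\mathcal S$. It is smooth over $[Y/\cG']$, which gives the remaining assertions.
\end{proof}

The same proof applies for $p=2$ whenever a local model diagram is known.

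\begin{remark}\label{rem:nolog}
In general $Y$ cannot be chosen log smooth over $\cO_E$. Nakayama \cite{Na} proved
that wild inertia acts trivially on the $\ell$-adic cohomology of the generic fiber
of a proper log smooth model. For $X=\Res_{F/K}\PP^1$, the group
$H^2(X_{\overline K},\mathbb{Q}_\ell(1))$ is the permutation representation on the
embeddings of $F$. So the variety in Example \ref{ex:hilbert} has no proper log
smooth model over $K$, or over any tame extension of $K$.
\end{remark}

\begin{remark}
The hypothesis $p^2\nmid e(F_j/K)$ was used in Lemmas \ref{lem:cluster} and
\ref{lem:center}. A cluster of size $p^2$ can contain smaller clusters that are
permuted by wild inertia. It can also have Schubert cells $\lambda<p^2\mu$ with
$\lambda$ divisible by $p$. In both situations our argument does not reduce the
Galois action to the translations (\ref{eq:translate}), and we leave this case open.
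\end{remark}

\end{document}
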